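# The exact Hausdorff measure and Minkowski content of the double and cut points of SLE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miller and Wu found the Hausdorff dimension $d$ of the double points and of the cut points of $\mathrm{SLE}_{\kappa'}$. For $\kappa'\in(4,8)$ we show that the exact Hausdorff gauge of both sets is $r^d(\log\log(1/r))^{1-d/2}$. For the cut points, and for the double points formed across a boundary hitting time, we also show that the Minkowski content exists almost surely and is a constant multiple of this Hausdorff measure. These results come from a theorem on the intersection of two flow lines of the Gaussian free field, valid for every angle gap at which such paths can touch.

## 1. Introduction

### 1.1. Overview

Let $\kappa'\in(4,8)$. Miller and Wu [MW17, Theorems 1.1 and 1.2] proved that the double points and the cut points of chordal $\mathrm{SLE}_{\kappa'}$ have dimensions
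$$d_{\rm double}=2-\frac{(12-\kappa')(4+\kappa')}{8\kappa'},\qquad d_{\rm cut}=3-\frac{3\kappa'}8 .$$
They deduced both from the dimension of the intersection of two flow lines of the Gaussian free field (GFF). Another proof is in [GHM20]. These arguments lose a factor $\epsilon^{o(1)}$ at scale $\epsilon$, so they do not identify a measure on the sets.

Several finer results are known. Zhan obtained sharp one point asymptotics for the two curves of a 2-SLE [Zha20a] and for the cut points of SLE with boundary arcs attached [Zha20b]. Conformally covariant measures on cut points were constructed through Liouville quantum gravity in [CL22, KMS23], and on CLE pivotal points in [CL22]. For $\kappa'=6$, the Minkowski content of cut and pivotal points exists [HLLS22, HLS22]. Its existence for general $\kappa'$ is posed as an open problem in [CL22].

The Minkowski content is also known to exist for the SLE trace [LR15] and the CLE gasket [MY26]. The exact gauge of the trace was found in [OAI26]; see [Zha26a, Zha26b] for its relation to the natural length and for sharp tail bounds.

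We determine the exact gauge and the Minkowski content of the intersection sets. To our knowledge, the gauge was not known for any $\kappa'\in(4,8)$, including $\kappa'=6$.

### 1.2. Main results

For $d\in(0,2)$ and small $r$, put
$$\phi_d(r)=r^d\big(\log\log(1/r)\big)^{1-d/2},$$
and let $\mathcal H^{\phi_d}$ be the Hausdorff measure with this gauge. Write $Y^\epsilon$ for the closed $\epsilon$-neighborhood of $Y$. We call a relatively closed subset $Y$ of an open set $O$ **$d$-exact in $O$**, with constant $c\in(0,\infty)$, if:

1. $\mathcal H^{\phi_d}|_Y$ is finite on compact subsets of $O$ and positive on every open set that meets $Y$;
2. for every $f\in C_c(O)$,
$$\lim_{\epsilon\to0}\epsilon^{d-2}\int_{Y^\epsilon}f(z)\,dz=c\int_Yf\,d\mathcal H^{\phi_d}.$$

In the theorems below, $c$ is deterministic and depends only on $\kappa'$, or on $\kappa$ and $\rho$.

**Theorem 1.1.** *Let $\eta$ be a chordal $\mathrm{SLE}_{\kappa'}$ in $\mathbf H$ with $\kappa'\in(4,8)$, let $\mathcal D$ be its set of double points, and let $d=d_{\rm double}$. Almost surely:*

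1. *$\mathcal H^{\phi_d}|_{\mathcal D}$ is $\sigma$-finite, and it is positive on every open set that meets $\eta$.*
2. *If $\tau$ is the hitting time of $[1,\infty)$, then $\eta([0,\tau])\cap\eta([\tau,\infty))\cap\mathbf H$ is nonempty and $d$-exact in $\mathbf H$.*

**Theorem 1.2.** *For $\kappa'\in(4,8)$, the set of cut points of chordal $\mathrm{SLE}_{\kappa'}$ is almost surely $d_{\rm cut}$-exact in $\mathbf H$.*

For $\kappa'=6$ the gauge of both sets is $r^{3/4}(\log\log(1/r))^{5/8}$. For every $\kappa'\in(4,8)$, both sets have zero ordinary Hausdorff measure in their own dimension. We do not treat $\kappa'\ge8$, where the double points lie on countably many $\mathrm{SLE}_{16/\kappa'}$-type curves, the setting of [LR15, OAI26].

Both theorems follow from the next one, which strengthens [MW17, Theorem 1.5] over its whole range of parameters.

**Theorem 1.3.** *Let $\kappa\in(0,4)$, and let $h$ be a GFF on $\mathbf H$ whose boundary data is piecewise constant with finitely many jumps. Let $\eta_{\theta_1},\eta_{\theta_2}$ be its flow lines from $0$, where $0<\theta_2-\theta_1<\pi\kappa/(4-\kappa)$. Put*
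$$\rho=\frac{\theta_2-\theta_1}{\pi}\Big(2-\frac\kappa2\Big)-2,\qquad A=\frac1{2\kappa}\Big(\rho+2+\frac\kappa2\Big)\Big(\rho+6-\frac\kappa2\Big).\tag{1.1}$$
*Then $\eta_{\theta_1}\cap\eta_{\theta_2}\cap\mathbf H$ is almost surely $(2-A)$-exact in $\mathbf H$.*

The proof starts from a sharp one point estimate. Let $\lambda=\pi/\sqrt\kappa$.

**Theorem 1.4.** *In Theorem 1.3, take $\theta_2=0$ and boundary data $-\lambda$ on $\mathbf R_-$ and $\lambda(3+\rho)$ on $\mathbf R_+$. There is $c\in(0,\infty)$ such that for all $z\in\mathbf H$,*
$$\lim_{\epsilon\to0}\epsilon^{-A}\,\mathbf P[\operatorname{dist}(z,\eta_{\theta_1}\cap\eta_{\theta_2})\le\epsilon]=c\,(\operatorname{Im}z)^{-A}(\sin\arg z)^{(\rho+4)(\rho+6-\kappa/2)/\kappa}.$$

### Outline

Section 2 sets up a Markovian family of pairs of flow lines. Section 3 proves Theorem 1.4 for this family. We use a martingale of the type in [SW05], and the idea of growing two curves until their conformal shape equilibrates is Zhan's [Zha20a]. Section 4 turns the one point estimate into an upper tail bound, using the locality of the GFF. Section 5 constructs the Minkowski content and identifies it with the Hausdorff measure. Section 6 proves Theorems 1.1–1.3.

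Obtaining a gauge from an upper tail bound and a matching supply of dense regions is a classical scheme [Tay64], and it is used for the trace in [OAI26]. There the tail comes from stopped Green densities, and the dense regions come from steering the curve along a prescribed path (see the account in [Zha26b]). Here the tail comes from a subadditive recursion, and the dense regions come from spirals. Our passage from convergence in probability to almost sure convergence has a counterpart in [MY26].

## 2. Preliminaries

Fix $\kappa\in(0,4)$ and $\rho\in(-2,\frac\kappa2-2)$. With $A\in(0,2)$ as in (1.1), set
$$d=2-A,\qquad\phi=\phi_d,\qquad q=\tfrac2\kappa\big(\rho+6-\tfrac\kappa2\big),\qquad\chi=\tfrac2{\sqrt\kappa}-\tfrac{\sqrt\kappa}2 .$$
Constants, including those in $\lesssim$ and $\asymp$, depend only on $\kappa$ and $\rho$ unless we say otherwise. For an open ball $B$, the concentric ball with $a$ times the radius is $aB$. The unit disk is $\mathbf D$, and $\mathrm{CR}$ denotes conformal radius.

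### 2.1. SLE and the GFF

A *configuration* $\mathfrak c=(D;x_1,v,x_2,u)$ is a simply connected domain $D\ne\mathbf C$ with four prime ends in counterclockwise order. The first three may coincide with each other, but not with $u$. It is *standard* if $x_1=v=x_2$.

For $D=\mathbf H$ and $u=\infty$, let $h$ be the GFF with boundary values
$$-\lambda,\quad\lambda,\quad\lambda(1+\rho),\quad\lambda(3+\rho)\qquad\text{on}\qquad(-\infty,x_1),\quad(x_1,v),\quad(v,x_2),\quad(x_2,\infty).$$
Let $\eta_1$ be the flow line of $h$ from $x_1$, and $\eta_2$ the flow line of $h-(\rho+2)\lambda$ from $x_2$. In other domains we use the field $h\circ g-\chi\arg g'$, where $g:D\to\mathbf H$ is conformal with $g(u)=\infty$. Put
$$X=\eta_1\cap\eta_2\cap D .$$
We use the following facts from [MS16a], reviewed in [MW17, Section 2].

**(F1)** In $\mathbf H$, the curve $\eta_1$ is an $\mathrm{SLE}_\kappa(\rho,2)$ with force points $v,x_2$, and $\eta_2$ has the mirror description. The curves are continuous, simple and transient, and they visit $X$ in the same order. After time $0$, $\eta_1$ can meet $\mathbf R$ only in $[v,x_2)$, and $\eta_2$ only in $(x_1,v]$ [MW17, Lemma 2.1 and Theorem 3.1].

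**(F2)** Call $T=(T_1,T_2)$ a *stopping point* if each event $\{T_1\le s,\,T_2\le t\}$ is determined by $\eta_1|_{[0,s]}$ and $\eta_2|_{[0,t]}$. Let $\mathcal F_T$ be generated by the stopped curves, and let $D_T$ be their complementary component adjacent to $u$. Given $\mathcal F_T$, on $\{T\text{ finite}\}$ the continuations are the pair of the configuration $(D_T;\eta_1(T_1),v_T,\eta_2(T_2),u)$. Here $v_T$ is the point between the tips where the boundary data changes. If the tips coincide, this configuration is standard.

For deterministic $T$ this is the Markov property of the coupling. The general case follows by dyadic approximation from above, because the laws depend continuously on the force points [MW17, Lemma 2.2].

**(F3)** $X$ meets any given nonempty open subset of $D$ with positive probability. Indeed, $\eta_1$ can enter the set, and $\eta_2$ can then hit a prescribed arc of its right side [MW17, Lemmas 2.3 and 2.5].

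We write $X_T$ for the set of common points in $D$ of the curves stopped at $T$. It is an initial segment of $X$. For a ball $B$ with $\overline B\subset D$, let $T(B)$ be the pair of hitting times of $\overline B$. We say that $B$ is *hit* if both are finite. In that case $B\subset D_{T(B)}$, because by (F1) neither curve swallows the tip of the other.

### 2.2. Martingales

Fix $z\in D$, and map $(D,z)$ to $(\mathbf D,0)$ with positive derivative at $z$. The marked points go to points with arguments $W_1,V,W_2,U$, where $U-2\pi<W_1\le V\le W_2<U$. The four gaps between consecutive points form the *shape* $\omega$ seen from $z$. Put $S(P)=\sin((U-P)/2)$ and
$$\Psi=\big(S(W_1)S(W_2)S(V)^{\rho/2}\big)^q,\qquad G(z)=\mathrm{CR}(z;D)^{-A}\,\Psi .$$
We write $\Psi(\omega)$ or $\Psi(z)$ as convenient. Since $S(V)\ge\min_iS(W_i)$ and $-2<\rho<0$,
$$\big(S(W_1)S(W_2)\big)^q\le\Psi\le\min_iS(W_i)^{q(1+\rho/2)}\le1.\tag{2.1}$$

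An *exploration* grows one curve at a time and switches at finitely many stopping times. We parameterize it by $t=\log(\mathrm{CR}(z;D)/\mathrm{CR}(z;D_t))$. It *dies* if the growing curve reaches $u$ or separates $z$ from $u$. Functions of the shape are set to zero after death.

While $\eta_i$ grows, the coordinate change of [SW05] makes it a radial SLE with an additional force point of weight $\kappa-8-\rho$ at $u$. Thus, for a Brownian motion $\mathsf B$ and each of the three angles $P$ other than $W_i$,
$$dP=\cot\frac{P-W_i}2\,dt,\qquad d\Big(W_1+W_2+\frac\rho2V+\frac{\kappa-8-\rho}2U\Big)=\sqrt\kappa\,d\mathsf B.\tag{2.2}$$
Write $\dot U=\cot((U-W_i)/2)$.

**Lemma 2.1.** *For every exploration, $e^{At}\Psi_t$ is a martingale. For every bounded stopping time $\tau$,*
$$\mathbf E\Big[\Psi_\tau\exp\Big(\frac{\kappa q^2}{32}\int_0^\tau\dot U^2\,dt\Big)\Big]\le1.\tag{2.3}$$
*Under the law weighted by this martingale, there is a Brownian motion $\widehat{\mathsf B}$ with*
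$$\big|(\rho+4)(U_t-U_0)-\sqrt\kappa\,\widehat{\mathsf B}_t\big|\le C.\tag{2.4}$$

*Proof.* For $P\in\{V,W_{3-i}\}$, the cotangent subtraction formula gives $d\log S(P)=-\frac12(1+\dot U\dot P)\,dt$. Apply Itô's formula to $\log S(W_i)$ and add. The terms $\dot U\dot P$ cancel, leaving
$$d\log\Psi=-\frac{q\sqrt\kappa}2\dot U\,d\mathsf B-\Big(\frac{\kappa q^2}8\dot U^2+A\Big)dt .$$
So, before death, both $e^{At}\Psi_t$ and $e^{At/2}\Psi_t^{1/2}\exp(\frac{\kappa q^2}{32}\int_0^t\dot U^2)$ are local martingales.

As death approaches, the harmonic measure of one of the two arcs between the growing tip and $u$ tends to zero. Hence $\Psi\to0$ by (2.1). Since $\Psi\le1$, the first two claims follow.

By Girsanov's theorem, $\widehat{\mathsf B}=\mathsf B+\frac{q\sqrt\kappa}2(U-U_0)$ is a Brownian motion under the weighted law. After this substitution the coefficients in (2.2) sum to $\rho+4$. The four angles differ by at most $2\pi$, which gives (2.4). ∎

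### 2.3. Estimates for conformal maps and the GFF

We use the Koebe estimates freely. We also use Jørgensen's theorem [Jør56]: a Euclidean disk contained in $D$ is convex for the hyperbolic metric of $D$. It implies that a conformal map $f:(D,w)\to(\mathbf D,0)$ with $f'(w)>0$ is starlike on $B(w,\operatorname{dist}(w,\partial D))$. The classical argument bound for starlike maps then gives
$$\Big|\arg\frac{f(x)}{x-w}\Big|\le\pi\qquad\text{for }|x-w|<\operatorname{dist}(w,\partial D).\tag{2.5}$$

On a small ball, a conformal map $f$ is close to a similarity. Also $\phi(ar)/\phi(r)\to a^d$ as $r\to0$. Hence $\mathcal H^\phi|_Y$, and any limit of the measures $\epsilon^{-A}\mathbf 1_{Y^\epsilon}\,dz$, transform under $f$ with the factor $|f'|^d$. In particular, $d$-exactness with a given constant is a local and conformally invariant property.

Let $\mathbf P_\infty$ be the law of the whole-plane GFF modulo $2\pi\chi$. Restrictions of fields are always viewed modulo $2\pi\chi$. If $\overline B\subset D$, the law of $h|_B$ in a configuration is equivalent to its law under $\mathbf P_\infty$ [MS17].

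**Lemma 2.2.** (i) *There is a constant $\Lambda$ such that, in every configuration with $\Lambda B\subset D$, every function $F\ge0$ of $h|_B$ satisfies $\mathbf E[F]\lesssim\mathbf E_\infty[F^2]^{1/2}$.*

(ii) *Let $B_j$ be finitely many balls with the $2B_j$ disjoint, and let $F_j\ge0$ be a function of $h|_{B_j}$. Then*
$$\log\mathbf E_\infty e^{\sum_jF_j}\lesssim\sum_j\mathbf E_\infty[e^{2F_j}-1],\qquad\mathbf E_\infty[F_1F_2F_3]\lesssim\prod_{j=1}^3\|F_j\|_2 .$$

*Proof.* (i) Take $B=\mathbf D$. On $\Lambda B$, realize the two fields as $h^0+H$ and $h^0+H_\infty$, where $h^0$ is a zero-boundary GFF independent of the harmonic parts. Choose representatives with $|H(0)-H_\infty(0)|\le2\pi\chi$.

The supremum over $2B$ of $\Lambda(|\nabla H|+|\nabla H_\infty|)$ has uniformly Gaussian tails. For the mean of $H$ this follows from the bounded boundary data and the Koebe bound on $\nabla\arg g'$. For the centered parts it follows from scaling and domination by the whole-plane covariance.

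Cut off $H-H_\infty$ between $B$ and $2B$. For large $\Lambda$, the exponential of the resulting Dirichlet energy has bounded mean. The Cameron–Martin formula and Cauchy–Schwarz give (i).

(ii) We use [CDP15, Theorem 1]: if the covariance of jointly Gaussian vectors $\xi_j$ is at most twice its block diagonal part, then $\mathbf E\prod f_j(\xi_j)\le\prod\|f_j(\xi_j)\|_2$ for all $f_j\ge0$.

Let $\psi_j$ be mean-zero test functions on $B_j$. Reflection extends a function on $B_j$ to the plane with twice the Dirichlet energy. By duality and Cauchy–Schwarz,
$$\operatorname{Var}\Big(h,\sum_j\psi_j\Big)\le2\sum_j\operatorname{Var}(h,\psi_j).$$
By finite-dimensional approximation, the inequality therefore applies to the fields $h|_{B_j}$ modulo all constants.

It remains to treat the constants. The differences between the circle averages on $\partial B_j$ and $\partial(2B_j)$ are independent $N(0,\log2)$ variables. They are independent of the field outside $\bigcup2B_j$ together with the fields $h|_{B_j}$ modulo all constants. Given the latter data, the averages on $\partial B_j$ modulo $2\pi\chi$ are thus independent with bounded densities. Averaging over them first and using Jensen's inequality gives
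$$\mathbf E_\infty\prod_j(1+F_j)\le\prod_j\|1+CF_j\|_2 .$$
Apply this to $e^{F_j}-1$ for the first claim, and to $tF_j$ with $t\to\infty$ for the second. ∎

## 3. The one point estimate

### 3.1. Separation and mixing

**Lemma 3.1.** *For each $\epsilon>0$ there are $\delta>0$ and an exploration of duration at most $1$ with the following property. From any shape, with probability at least $1-\epsilon$, it either dies or ends with all four gaps at least $\delta$.*

*Proof.* Fix $t\le\frac12$ and $s\ll t$. Grow $\eta_i$ until both gaps adjacent to $W_i$ are at least $s$, or until time $t$. Let $\Gamma$ be the sum of these two gaps. By (2.2), $\Gamma$ increases, the other two gaps decrease, and $\dot\Gamma\gtrsim1/\Gamma$ while $\Gamma\le1$. So $\Gamma_\tau\gtrsim\sqrt\tau$, and the first time $\tau_0$ with $\Gamma\ge3s$ is $O(s^2)$.

From $\tau_0$ until we stop, $W_i$ stays within $s$ of one fixed neighbor $P$. Then $P$ moves monotonically with speed at least $1/s$. The coefficients in (2.2) sum to $(\kappa-4)/2\neq0$. Hence reaching time $t$ forces $|\mathsf B_t-\mathsf B_{t/2}|\ge ct/s-C$. The probability of this tends to zero as $s\to0$, uniformly in the shape.

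Suppose next that the other two gaps are initially at least $s_0$. While they exceed $s_0/2$, the two points other than $W_i$ and $P$ are at distance $\gtrsim\min(\sqrt\tau,s_0)$ from $W_i$ at each time $\tau\ge\tau_0$. So they move by $O(\sqrt t+t/s_0)$.

The increments of $W_i$ and $P$ after $\tau_0$ agree up to $s$. Their coefficients in (2.2) sum to $1+\rho/2$ or $(\kappa-6-\rho)/2$, and neither is zero. Consequently $\Gamma$ increases by at most
$$C\Big(\sup_{[0,t]}|\mathsf B|+s+\sqrt t+t/s_0\Big).$$
For small $t$ this is less than $s_0/2$ with high probability, and then the other two gaps remain above $s_0/2$.

Apply the first part to $\eta_1$. Then apply both parts to $\eta_2$, taking $s_0$ to be the separation obtained for $\eta_1$. ∎

**Lemma 3.2.** *There are $L>4$ and a probability measure $\nu$ on shapes with the following property. Suppose that all gaps are at least $\delta$ at a time $t_0\le2$. Grow $\eta_1$ until time $L-2$, then $\eta_2$ until time $L-1$, then $\eta_1$ until time $L$. The conditional law of $\omega_L$ is at least $\alpha\nu$, where $\alpha=\alpha(\delta)>0$.*

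*Proof.* While $\eta_1$ grows and all gaps are positive, the three differences $y_j=P_j-W_1$ solve
$$dy_j=-\sqrt\kappa\,d\mathsf B+\big(\cot(y_j/2)+b(y)\big)\,dt$$
with a common smooth $b$. Modulo the noise direction $(1,1,1)$, the iterated brackets with the drift are multiples of $(\cot^{(k)}(y_j/2))_j$, $k\ge1$. These vectors span $\mathbf R^3$. Otherwise a nontrivial combination of the functions $s\mapsto\cot((y_j+s)/2)$ would be constant, although their poles are distinct.

By Hörmander's theorem, the diffusion killed when a gap vanishes has a jointly continuous transition density. So each shape $\omega_*$ with positive gaps has a neighborhood $O$ from which the laws at time $1$ all dominate one nonzero measure.

Take $\omega_*$ to be the shape seen from $0$ in $\mathbf C\setminus((-\infty,-a]\cup[1,\infty))$, with $x_1=1$, $x_2=-a$, and $v,u$ at infinity. Choose $a$ so that the second slit reduces the conformal radius by the factor $e$. It remains to reach $O$ at time $L-1$.

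Work in $\mathbf D$. Draw a radial slit from $x_1$ until time $L-2$. Then draw a disjoint smooth slit from $x_2$ that runs near the circle to the opposite radius and follows that radius until time $L-1$. By the Beurling estimate, the resulting shape tends to $\omega_*$ as $L\to\infty$, uniformly in $t_0$ and the initial shape. Fix $L$ so that it lies in $O$.

The two slits have continuous driving functions that avoid the other marked points. By Girsanov's theorem, the actual driving functions stay uniformly close to these with positive probability. By (2.2), we then have $\omega_{L-1}\in O$. The bound is locally uniform in $t_0$ and the initial shape, and compactness finishes the proof. ∎

A *step* consists of two explorations from Lemma 3.1, with parameters $\epsilon_1$ and $\epsilon_2$, followed by the exploration of Lemma 3.2. It has duration $L$. Put $Kf(\omega)=e^{AL}\mathbf E_\omega[f(\omega_L)]$, so that $K\Psi=\Psi$.

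**Proposition 3.3.** *For suitable $\epsilon_1,\epsilon_2$ the following hold.*

1. *$K^n1\le2^{-n}+C\Psi$ for all $n$.*
2. *$K(\omega,\cdot)\gtrsim\nu$ whenever $\Psi(\omega)\ge17^{-q}$.*
3. *There is a finite nonzero measure $\pi$ such that $K^nf\to\pi(f)\Psi$ uniformly, for every bounded measurable $f$.*

*Proof.* Take $\epsilon_1=e^{-AL}/2$. By (2.1) and Lemma 2.1, the first exploration ends in a separated shape with probability $O(\Psi(\omega))$. Hence $K1\le\frac12+C_0\Psi$, with $C_0$ independent of $\epsilon_2$. Iteration gives the first claim.

By Lemma 2.1, both separating explorations survive with probability at least $e^{-2A}\Psi(\omega)$. Let $\delta_0=\min(17^{-q},1/(5C_0))$ and $\epsilon_2=e^{-2A}\delta_0/2$. Lemma 3.2 then gives $K(\omega,\cdot)\gtrsim\nu$ on $\{\Psi\ge\delta_0\}$.

We use Harris' theorem in the form of [HM11, Theorem 1.2]. Suppose a Markov kernel $P$ satisfies $P\mathcal V\le\frac12\mathcal V+C_0$ for some $\mathcal V\ge1$, and dominates a fixed nonzero measure on $\{\mathcal V\le5C_0\}$. Then it has an invariant law $\hat\pi$, and $|P^ng-\hat\pi(g)|\lesssim\gamma^n\mathcal V$ for $|g|\le\mathcal V$, with $\gamma<1$.

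Apply this to $Pg=K(\Psi g)/\Psi$, $\mathcal V=1/\Psi$ and $g=f/\Psi$. The last claim follows with $\pi=\hat\pi/\Psi$. ∎

### 3.2. Hitting probabilities

The next theorem contains Theorem 1.4.

**Theorem 3.4.** *There are $\beta,c_0>0$ such that, in every configuration, for $R=\mathrm{CR}(z;D)$ and $\epsilon<\operatorname{dist}(z,\partial D)$,*
$$\mathbf P[B(z,\epsilon)\text{ is hit}]\lesssim(\epsilon/R)^A\big(\Psi(z)+(\epsilon/R)^\beta\big),\tag{3.1}$$
$$\lim_{\epsilon\to0}\epsilon^{-A}\,\mathbf P[\operatorname{dist}(z,X)\le\epsilon]=c_0G(z).\tag{3.2}$$

*Proof.* If $B(z,\epsilon)$ is hit and $\epsilon<Re^{-nL}/4$, the exploration survives $n$ steps. This has probability $e^{-AnL}K^n1$, so (3.1) follows from Proposition 3.3.

For $s\ge1$, let $p_s(\omega)=e^{As}\mathbf P[\operatorname{dist}(0,X)\le e^{-s}]$, computed in the disk configuration of shape $\omega$. In the given configuration, let $p(\tau)=e^{A\tau}\mathbf P[\operatorname{dist}(z,X)\le Re^{-\tau}]$.

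For $t=t_0+nL$ with $t_0\in[0,L)$, grow $\eta_1$ for time $t_0$ and then make $n$ steps. Put $\iota=3e^{-s}$. By (F2) and Koebe distortion,
$$e^{-A\iota}p(t+s+\iota)\le e^{At}\mathbf E[p_s(\omega_t)]\le e^{A\iota}p(t+s-\iota).\tag{3.3}$$
By Proposition 3.3 and Lemma 2.1, the middle term tends to $\pi(p_s)\Psi(z)$ as $t\to\infty$. Therefore
$$e^{-A\iota}\limsup p\le\pi(p_s)\Psi(z)\le e^{A\iota}\liminf p .$$
Here $0<\pi(p_s)<\infty$ by (F3). Letting $s\to\infty$ proves (3.2), with $c_0=\lim\pi(p_s)\in(0,\infty)$. ∎

## 4. The upper tail

### 4.1. Local intersection sets

The field near a ball does not determine $X$ there, but it leaves only finitely many possibilities.

**Lemma 4.1.** *To each ball $B$ one can assign a finite family $\mathcal Y(B)$ of compact subsets of $\overline B$, as a function of $h|_{2B}$ that commutes with translations and dilations, so that:*

(a) *In every configuration with $\overline{2B}\subset D$, almost surely $X\cap\overline B\in\mathcal Y(B)$.*

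(b) *If $2B'\subset2B$, then $\mathbf P_\infty$-almost surely each member of $\mathcal Y(B)$ agrees on $\overline B\cap\overline{B'}$ with a member of $\mathcal Y(B')$.*

(c) *Let $\mathcal A_k$ be Borel classes of compact sets. If $\mathbf P[X\cap\overline B\in\mathcal A_k]\to0$ in every configuration as in* (a), *then $\mathbf P_\infty[\mathcal Y(B)\cap\mathcal A_k\ne\emptyset]\to0$.*

*Proof.* It suffices to treat $B=\mathbf D$. Fix $i\in\{1,2\}$. For rational $x$, let $\eta^x$ be the flow line from $x$ with the angle of $\eta_i$, stopped on leaving $2\mathbf D$. It is determined by $h|_{2\mathbf D}$ [MS17]. We need two standard merging properties.

First, there is a finite set $F$ of rational points with this property: for each rational $x$ with $1.3<|x|<1.7$, the path $\eta^x$ merges with some $\eta^a$, $a\in F$, before either leaves $B(x,0.1)$. Indeed, the associated whole-plane space-filling SLE is continuous and transient. The flow lines from two rational points lie, until they merge, in its segment between those points ([MS17, Theorem 1.16], [DMS21, Section 1.4.1]). Divide a segment covering $2\mathbf D$, at visits to rational points, into finitely many pieces of small diameter. We take $F$ to be the first suitable set in a fixed enumeration, so that it is a function of $h|_{2\mathbf D}$.

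Second, for each arc of $\eta_i$ in $2\mathbf D$, there are paths $\eta^x$ that merge into that arc with arbitrarily small diameter. To see this, condition on $\eta_i$ up to a rational time. Map the remaining domain to $\mathbf H$, sending to $0$ the outer side of the point visited at an earlier rational time. Take rational points whose images $z_k$ tend to $0$. By scaling, absolute continuity and the merging rule [MS17, Theorem 1.7 and Section 3], the flow line from $z_k$ merges into the boundary within distance $3\operatorname{Im}z_k$ with probability bounded below, for large $k$. So this happens infinitely often with positive probability. The germ of the field at $0$ is trivial, so that probability is one.

Now consider an excursion of $\eta_i$ in $2\mathbf D$ that reaches $\overline{\mathbf D}$. Apply the two properties near its first crossing of $\{|x|=3/2\}$. Some $\eta^a$, $a\in F$, merges with the excursion before either reaches $\overline{\mathbf D}$. Thus $\eta_i\cap\overline{\mathbf D}$ is a union of sets $\eta^a\cap\overline{\mathbf D}$ with $a\in F$. Doing this for both $i$ gives finitely many candidates $Y_1,\dots,Y_m$ for $X\cap\overline{\mathbf D}$. They are functions of $h|_{2\mathbf D}$ and do not depend on the configuration.

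Let $p_j^{\mathfrak c}$ be the conditional probability, in the configuration $\mathfrak c$ and given $h|_{2\mathbf D}$, that $X\cap\overline{\mathbf D}=Y_j$. For each $j$, the essential union over $\mathfrak c$ of the events $\{p_j^{\mathfrak c}>0\}$ is attained by countably many configurations $\mathfrak c_l$. Define
$$\mathcal Y(\mathbf D)=\{Y_j:p_j^{\mathfrak c_l}>0\text{ for some }l\}.$$
Then (a) holds. Applying (a) to $B'$ in the configuration $\mathfrak c_l$ and conditioning on $h|_{2\mathbf D}$ gives (b).

The hypothesis of (c) gives $\mathbf E_{\mathfrak c_l}[p_j^{\mathfrak c_l};\,Y_j\in\mathcal A_k]\to0$. By equivalence of laws, $\mathbf P_\infty[p_j^{\mathfrak c_l}>0,\,Y_j\in\mathcal A_k]\to0$. Outside an event of arbitrarily small probability, a fixed finite set of pairs $(j,l)$ produces all of $\mathcal Y(\mathbf D)$. This proves (c). ∎

### 4.2. From tightness to a tail bound

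Let $\operatorname{cov}_\epsilon(Y)$ be the least number of balls of radius $\epsilon$ that cover $Y$. For $\epsilon\le1$, put
$$Z_\epsilon=\epsilon^d\max_{Y\in\mathcal Y(\mathbf D)}\operatorname{cov}_\epsilon(Y)\lesssim\epsilon^{-A}.$$

**Proposition 4.2.** *Uniformly in $\epsilon\le1$, we have $\mathbf P_\infty[Z_\epsilon>t]\lesssim\exp(-ct^{2/A})$.*

*Proof.* By (3.1), $\epsilon^d\operatorname{cov}_\epsilon(X\cap\overline{\mathbf D})$ has bounded mean in every configuration with $\overline{2\mathbf D}\subset D$. By Lemma 4.1(c), the family $(Z_\epsilon)$ is tight.

Let $\epsilon\le a\le\frac12$. Cover $\overline{\mathbf D}$ by $O(a^{-2})$ balls $B_j$ of radius $a$ centered in $\overline{\mathbf D}$. Choose them to fall into boundedly many classes, with the $4B_j$ disjoint within each class. By Lemma 4.1(b), $Z_\epsilon\le a^d\sum_jZ^{(j)}$, where $Z^{(j)}$ is a function of $h|_{2B_j}$ with the law of $Z_{\epsilon/a}$. Hölder's inequality across classes and Lemma 2.2(ii) give constants $C,m$ with
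$$\log\mathbf E_\infty e^{sZ_\epsilon}\le Ca^{-2}\,\mathbf E_\infty\big[\exp(msa^dZ_{\epsilon/a})-1\big],\qquad s>0.\tag{4.1}$$

We claim that $\mathbf E_\infty e^{s_0Z_\epsilon}\le2$ for some $s_0>0$ and all $\epsilon$. Fix $a$ so small that
$$ma^{d/2}\le\tfrac12,\qquad2Ca^{-2}\exp\big(-\tfrac12a^{-d/2}\big)\le\tfrac13 .$$
For $\epsilon>a$, the claim holds if $s_0$ is small. Suppose it holds for $Z=Z_{\epsilon/a}$, and consider the right side of (4.1) with $s=s_0$.

On $\{s_0Z>a^{-d/2}\}$ the integrand is at most $e^{s_0Z}\exp(-\frac12a^{-d/2})$, so this event contributes at most $\frac13$. On the complement the integrand is at most $2\min(s_0Z,1)$. By tightness, this contributes at most $\frac13$ if $s_0$ is small, independently of $\epsilon$. Since $e^{2/3}<2$, the claim follows by induction.

Now use (4.1) for arbitrary $a\in[\epsilon,\frac12]$, with $s=s_0/(ma^d)$. Markov's inequality gives $\mathbf P_\infty[Z_\epsilon>C'a^{-A}]\le\exp(-a^{-2})$. For $a<\epsilon$ this event is empty if $C'$ is large. ∎

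Define $\mu_\epsilon(dz)=\epsilon^{-A}\mathbf 1_{X^\epsilon}(z)\,dz$. By Lemma 2.2(i), Lemma 4.1(a) and scaling, every configuration with $B(z,4\Lambda r)\subset D$ satisfies
$$\mathbf P[\mu_\epsilon(B(z,r))>tr^d]\lesssim\exp(-ct^{2/A}),\qquad\epsilon\le r.\tag{4.2}$$
A union bound then gives, for compact $J\subset D$, $p<\infty$ and small $r\ge\epsilon$,
$$\|\mu_\epsilon(J)\|_p\lesssim1,\qquad\Big\|\sup_{x\in J}\mu_\epsilon(B(x,r))\Big\|_p\lesssim r^{d/2}.\tag{4.3}$$
The constants in (4.3) may depend on $J$, $D$ and $p$.

## 5. The intersection of flow lines

In this section we prove that, in every configuration, $X$ is almost surely $d$-exact in $D$.

### 5.1. Construction of the measure

**Proposition 5.1.** *There is a random non-atomic Radon measure $\mu$ on $D$ such that $\mu_\epsilon(f)\to\mu(f)$ in $L^2$ for every $f\in C_c(D)$. Its mean is $c_0G(z)\,dz$, and its support is almost surely $X$.*

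*Proof.* Take $f\ge0$, and let $J\subset D$ be a compact neighborhood of its support. For closed $Y$, set
$$\Delta(Y)=\epsilon^{-A}\int_{Y^\epsilon}f-(\epsilon')^{-A}\int_{Y^{\epsilon'}}f .$$
Fix a small $r$. Let $y_0$ be the first point of $X\cap J$, and let $y_{k+1}$ be the first later point of $X\cap J$ at distance at least $r$ from $y_k$. There are finitely many such points. By (F1), the two times at which $y_k$ is visited form a stopping point $T_k$.

Let $X_k$ be the part of $X\cap J$ from $y_k$ onward. Let $Y_k$ be the part from $y_k$ to $y_{k+1}$, or to the end if there is no $y_{k+1}$. Both sets are empty if there is no $y_k$. We claim that, as $\epsilon,\epsilon'\to0$, in $L^2$,
$$\Delta(X_k)-\Delta(Y_k)-\Delta(X_{k+1})\to0,\qquad\mathbf E[\Delta(X_{k+1})\mid\mathcal F_{T_{k+1}}]\to0.\tag{5.1}$$

The compact sets $Y_k$ and $X_{k+1}$ share only $y_{k+1}$. So the overlap of their neighborhoods shrinks to that point, and (4.3) gives the first limit.

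For the second limit, put $T=T_{k+1}$ and multiply $f$ by an $\mathcal F_T$-measurable cutoff with compact support in $D_T$. The conditional mean then tends to zero by (F2), Theorem 3.4 and dominated convergence. This convergence holds in $L^2$ by (4.3). The configuration at $T$ is standard, so $X_{k+1}$ meets $\partial D_T$ only at $y_{k+1}$. As the cutoff increases to $1$, the omitted part of $X_{k+1}$ therefore shrinks to $y_{k+1}$, and (4.3) controls its contribution. This proves (5.1).

Since $\Delta(Y_k)$ is $\mathcal F_{T_{k+1}}$-measurable, (5.1) and (4.3) give, for each $m$,
$$\limsup\mathbf E[\Delta(X_0)^2]\le\limsup\mathbf E\sum_{k<m}\Delta(Y_k)^2+C\,\mathbf P[y_m\text{ exists}]^{1/2}.$$
Each $Y_k$ lies in two balls of radius $r$, and $\sum_{k<m}|\Delta(Y_k)|\le\mu_\epsilon(f)+\mu_{\epsilon'}(f)+o(1)$. By (4.3), the first term on the right is $O(r^{d/2})$, uniformly in $m$. Let $m\to\infty$ and then $r\to0$. It follows that $\mu_\epsilon(f)$ is Cauchy in $L^2$.

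The limit $\mu$ is carried by $X$, has no atoms by (4.3), and has mean $c_0G$ by Theorem 3.4. For any stopping point $T$, the restriction $\mu|_{X_T}$ is $\mathcal F_T$-measurable. Indeed, $X_T$ agrees with $X$ near each of its points, except possibly the last one.

To find the support, first take the standard configuration in $\mathbf H$ started at $0$. Let $T^R$ be the pair of exit times from $B(0,R)$. The events $\{\mu(X_{T^R})>0\}$ increase to $\{\mu\ne0\}$, and by scaling their probability does not depend on $R$. So they all agree almost surely with an event of positive probability that depends only on the germ of $h$ at $0$. They therefore have probability one. In a general configuration, apply this and (F2) at the first point of $X$ in each closed rational ball. ∎

The measure $\mu$ is conformally covariant, and (4.2) holds with $\mu$ in place of $\mu_\epsilon$.

### 5.2. The lower bound

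**Proposition 5.2.** *Almost surely, $\mu\lesssim\mathcal H^\phi|_X$.*

*Proof.* Fix a compact $J\subset D$, and let $B$ be a ball of small radius $r$ centered in $J$. Condition on $\mathcal F_{T(4\Lambda B)}$, and use (3.1) and (4.2):
$$\mathbf P[\mu(B)>tr^d]\le C_J\,r^A\exp(-ct^{2/A}).$$
For $r=2^{-n}$, choose $O(r^{-2})$ such balls so that each $B(x,r/2)$ with $x\in J$ lies in one of them. If $t_0$ is large in terms of $c$, then
$$\mathbf E\sum_B\mu(B)\,\mathbf 1\{\mu(B)>t_0\phi(r)\}\le C'_J\,n^{-2}.$$
Summing over $n$ shows that $\limsup_{r\to0}\mu(B(x,r))/\phi(r)\lesssim t_0$ for $\mu$-almost every $x$. The mass distribution principle gives the claim. ∎

### 5.3. The upper bound

We need to produce mass of order $N^A$ in a unit square at cost $e^{-CN^2}$. By (2.4), this is the cost of making the curves spiral $N$ times around a point. To leave the spiral, they must pass through about $N^2$ regions of size $1/N$, each contributing mass about $N^{-d}$.

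**Lemma 5.3.** *Let $D_2\subset D_1$ be two domains of an exploration seen from $w$, with conformal radii $b/e$ and $b$. Suppose that $U$ increases by at least $N$ between them. Then every path in $D_2$ from $B(w,b/100)$ to $u$ has length at least $cb(N-C)$ in $B(w,2b)$.*

*Proof.* Keep only the part $\gamma$ of the path after its last visit to $\overline{B(w,b/100)}$. Let $f_j:(D_j,w)\to(\mathbf D,0)$ be the normalized maps. The function $\arg(f_2/f_1)$ tends at $u$ to the increment of $U$. By (2.5), its absolute value at the start of $\gamma$ is at most $2\pi$. So for some $j$, a continuous branch of $\arg f_j$ changes along $\gamma$ by at least $N/2-\pi$.

Let $\sigma$ be the segment from $w$ to a nearest point of $\partial D_j$. Its length is at most $b$. The lifts of $\sigma$ under $\log f_j$ are disjoint crosscuts of the left half-plane that differ by multiples of $2\pi i$. By (2.5), each lies in a horizontal strip of height $2\pi$. Thus the lift of $\gamma$ meets at least $c(N-C)$ consecutive lifts of $\sigma$.

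Between its first visits to two consecutive lifts, $\gamma$ starts in $\overline{B(w,b)}$ and winds once around $w$ outside $B(w,b/100)$. Each such arc has length $\gtrsim b$ in $B(w,2b)$. ∎

**Lemma 5.4.** *There are $R_0,c>0$ with the following property. In any configuration in $\mathbf H$ with $u=\infty$ and $x_1,v,x_2\in[-4,4]$, there is a stopping point at which, with probability at least $c$, the tips coincide and the stopped curves lie in $B(0,R_0)$.*

*Proof.* Represent each shape in $\mathbf H$ with $z=i$ and $u=\infty$. Let $\mathcal G$ be the set of shapes with $\Psi\ge c'$ for which, with probability at least $c'$, both curves reach a common point of $\overline{B(i,1/2)}$ before leaving $B(0,R')$. By (F3), $\nu(\mathcal G)>0$ for suitable $c'$ and $R'$.

In the given configuration, $\Psi(i)\ge17^{-q}$ by (2.1). So one step seen from $i$ ends in $\mathcal G$ with probability $\gtrsim1$, by Proposition 3.3.

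If a curve $\eta_j$ reaches $\partial B(0,R)$ during the step, then $S(W_j)\lesssim1/R$ at that time. By (2.1) and optional stopping, the probability that this happens and the step ends in $\mathcal G$ tends to zero uniformly as $R\to\infty$.

Fix a large $R$, and after the step use the event defining $\mathcal G$. The map removing a hull contained in $B(0,R)$ moves points by at most $3R$. So the curves stay within distance $O(R+R')$ of $0$ until they meet. ∎

For a square $Q$ of side $r$, let $B_Q$ be the concentric ball of radius $r$. Squares are half-open.

**Lemma 5.5.** *There is $a>0$ such that the following holds for all large $n$. Let $Q$ be a unit square with center $w$, in a configuration with $\operatorname{dist}(w,\partial D)=1$ and $\Psi(w)\ge n^{-2}$. Divide $Q$ into squares $Q'$ of side $2^{-n}$. Call $Q'$* marked *if $B_{Q'}$ is hit and*
$$\mu\big(Q\cap X_{T(B_{Q'})}\big)\ge a(\log n)^{A/2}.$$
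*Then $\mathbf E\sum_{Q'\text{ marked}}\mu(Q')\ge n^{-1/2}\Psi(w)$.*

*Proof.* Let $b$ be a small absolute constant, fixed in Step 2, and put $B_*=B(w,b/100)$.

*Step 1: the spiral.* Explore as seen from $w$. Grow $\eta_1$ until it hits $\overline{B_*}$, and then grow $\eta_2$ until it does. The duration $\tau$ is bounded. Let $E_0$ be the event that the exploration survives and that $U$ increases by at least $N=(c_1\log n)^{1/2}$ while the conformal radius falls from $b$ to $b/e$.

By (2.4), the weighted probability of $E_0$ is at least $e^{-CN^2}\ge n^{-1/4}$ for small $c_1$. Hence $\mathbf E[\Psi_\tau;E_0]\gtrsim n^{-1/4}\Psi(w)\ge n^{-9/4}$. By (2.3), we can choose $C_1$ with
$$\mathbf E\Big[\Psi_\tau;\ \int_0^\tau\dot U^2>C_1\log n\Big]\le n^{-3}.$$
Since $\Psi_\tau\le1$, the event $E=E_0\cap\{\int_0^\tau\dot U^2\le C_1\log n\}$ satisfies
$$\mathbf P[E]\gtrsim n^{-1/4}\Psi(w).\tag{5.2}$$
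From now on we condition on the exploration and work on $E$.

*Step 2: the way out.* Let $g_0:D\to\mathbf H$ send $w$ to $i$ and $u$ to $\infty$. Let $g_\tau:D_\tau\to\mathbf H$ be its composition with the chordal Loewner map of the explored hull. Then $\operatorname{Im}g_\tau\le\operatorname{Im}g_0\lesssim1$ on $Q\cap D_\tau$. The Loewner equation, in our time parameter, gives
$$\operatorname{Im}g_\tau(w)=\exp\Big(-\frac12\int_0^\tau(1+\dot U^2)\,dt\Big)\gtrsim n^{-C_1/2}.$$

Choose $w'\in B_*$ with $\operatorname{Im}g_\tau(w')\ge\frac12\sup_{B_*}\operatorname{Im}g_\tau$. Rescale $g_\tau$ affinely to a map $g$ with $g(w')=i$. Then $\operatorname{Im}g\lesssim n^{C_1/2}$ on $Q\cap D_\tau$.

Both tips lie on $\partial B_*$. By Jørgensen's theorem, the geodesics from $w'$ to the tips lie in $\overline{B_*}$, where $\operatorname{Im}g\le2$. So $g$ sends the tips into $[-4,4]$.

For $j\ge0$, put $B_j=B(2^ji,2^{j-2})$ and $\delta_j=2^j|(g^{-1})'(2^ji)|$. Let $\mathcal J$ be the set of $j$ for which the arc $g^{-1}([2^ji,2^{j+1}i])$ meets $B(w,2b)$. By Koebe distortion, $\delta_j\lesssim b$ and $g^{-1}(B_j)\subset B(w,Cb)$ for $j\in\mathcal J$, with absolute constants. Fix $b$ so that $B(w,Cb)\subset Q$.

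The $j$th arc has length $\asymp\delta_j$, and the sets $g^{-1}(B_j)$ are disjoint with areas $\asymp\delta_j^2$. Lemma 5.3 and the bound on $\operatorname{Im}g$ therefore give
$$\sum_{j\in\mathcal J}\delta_j\gtrsim N,\qquad\sum_{j\in\mathcal J}\delta_j^2\lesssim1,\qquad\#\mathcal J\lesssim N^2 .$$
The indices with $\delta_j>C_2/N$ or $\delta_j<1/(C_2N)$ contribute $O(N/C_2)$ to the first sum. Taking $C_2$ large leaves a set $\mathcal J'\subset\mathcal J$ with
$$\#\mathcal J'\gtrsim N^2,\qquad\delta_j\asymp1/N\quad\text{for }j\in\mathcal J'.$$

*Step 3: collecting mass.* By Lemma 5.4, with conditional probability $\gtrsim1$ the images of the curves under $g$ meet at a stopping point inside $B(0,R_0)$. Remove the new hull and send the common tip to $0$. This moves points by $O(1)$ and leaves a standard pair, with intersection set $\tilde X$ and measure $\tilde\mu$.

For $j\in\mathcal J'$ larger than a constant $j_0$, the map back to the original domain sends $\frac12B_j$ into $Q$, with derivative $\asymp2^{-j}/N$. Let $T^R$ be the exit times from $B(0,R)$ for the standard pair, and put
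$$\xi_j=\min\big\{1,\ 2^{-jd}\tilde\mu\big(\tfrac12B_j\cap\tilde X_{T^{R_12^j}}\big)\big\}.$$
For a large constant $R_1$, scaling gives $\mathbf E\xi_j=\mathbf E\xi_0>0$.

Let $k=\max\mathcal J'$, and sum $\xi_j$ over those $j\in\mathcal J'$ with $j>j_0$ and $R_12^j\le2^{k-1}$. This omits boundedly many indices. Since $0\le\xi_j\le1$, the sum is $\gtrsim N^2$ with probability $\gtrsim1$. This event is determined at $T'=T^{2^{k-1}}$. On it, for a suitable $a>0$,
$$\mu(Q\cap X_{T'})\ge cN^2N^{-d}\ge a(\log n)^{A/2}.$$

At $T'$, the stopped standard pair lies in $\overline{B(0,2^{k-1})}$. So $G\gtrsim2^{-kA}$ on $\frac12B_k$ in the remaining configuration. The set $O\subset Q$ corresponding to $\frac12B_k$ thus satisfies $\mathbf E[\mu(O)\mid\mathcal F_{T'}]\gtrsim N^{-d}$.

Moreover, $O$ is at distance $\gtrsim1/N\gg2^{-n}$ from the stopped curves. Every $Q'$ that meets $O\cap X$ therefore has $T(B_{Q'})\ge T'$, and is marked. With (5.2),
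$$\mathbf E\sum_{Q'\text{ marked}}\mu(Q')\gtrsim n^{-1/4}N^{-d}\,\Psi(w).$$
This proves the lemma for large $n$. ∎

**Proposition 5.6.** *Almost surely, $\mathcal H^\phi|_X\lesssim\mu$.*

*Proof.* Fix a compact $J\subset D$ and a large $n$, and put $r_k=2^{-kn}$. Constants in bounds on expectations may depend on $J$ and $D$.

Generation $1$ consists of the dyadic squares of side $r_1$ that meet $J$. Generation $k$ consists of their dyadic subsquares of side $r_k$. Mark the children of each square by the rescaled rule of Lemma 5.5.

Call $Q$ *clean* if $B_Q$ is hit and neither $Q$ nor any ancestor is marked. The balls $B_Q$ are nested along lines of descent, so this event belongs to $\mathcal F_{T(B_Q)}$. Let
$$m_k=\mathbf E\sum_{Q\text{ clean, of generation }k}\mu(Q).$$

Let $\Psi_Q$ be the value of $\Psi$ at the center of $Q$ at $T(B_Q)$. By Proposition 5.1 and Harnack's inequality,
$$\mathbf E[\mu(Q)\mid\mathcal F_{T(B_Q)}]\asymp r_k^d\,\Psi_Q .$$
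If $\Psi_Q\ge n^{-2}$, Lemma 5.5 shows that a fraction $\gtrsim n^{-1/2}$ of this mean lies in marked children. By (3.1), the expected number of squares of generation $k$ with $B_Q$ hit is $O(r_k^{-d})$. So the squares with $\Psi_Q<n^{-2}$ contribute $O(n^{-2})$ to $m_k$. Consequently
$$m_{k+1}\le(1-cn^{-1/2})\,m_k+Cn^{-2}.$$
Since $m_1\lesssim1$, we get $m_n\lesssim1/n$.

Let $\mathcal R$ be the family of children $Q'$ of clean squares of generation $n$ for which $B_{Q'}$ is hit. Applying (3.1) conditionally,
$$r_{n+1}^d\,\mathbf E[\#\mathcal R]\lesssim\mathbf E\sum_{Q\text{ clean, of generation }n}r_n^d\big(\Psi_Q+2^{-\beta n}\big)\lesssim1/n .$$
For $k\le n+1$ we have $\phi(\sqrt2r_k)\lesssim r_k^d(\log n)^{A/2}$. Hence $\mathbf E\sum_{Q'\in\mathcal R}\phi(\operatorname{diam}Q')\to0$.

Every point of $X\cap J$ not covered by $\mathcal R$ lies in a square $Q$ of generation at most $n$ that has a marked child. Such a square satisfies $\phi(\operatorname{diam}Q)\le C\mu(Q)$, with $C$ independent of $J$ and $D$. The maximal such squares are disjoint, so the sum of $\phi(\operatorname{diam}Q)$ over them is at most $C\mu(J^{2r_1})$.

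Letting $n\to\infty$ along a subsequence gives $\mathcal H^\phi(X\cap J)\le C\mu(J)$. Apply this to all finite unions of closed dyadic squares in $D$. ∎

### 5.4. Identification and almost sure convergence

**Proposition 5.7.** *There is a constant $c_*\in(0,\infty)$ such that almost surely $\mu=c_*\mathcal H^\phi|_X$.*

*Proof.* Let $\mu'=\mathcal H^\phi|_X$. By Propositions 5.2 and 5.6, $\mu'\asymp\mu$.

Repeat the proof of (3.2), now with $p_s(\omega)=e^{2s}\mathbf E\mu'(B(0,e^{-s}))$ and $p(\tau)=e^{2\tau}R^{-d}\mathbf E\mu'(B(z,Re^{-\tau}))$. The function $p_s$ is positive and bounded. By conformal covariance and $2-d=A$, the inequalities (3.3) hold with factors $e^{\pm C\iota}$. Hence $\epsilon^{-2}\mathbf E\mu'(B(z,\epsilon))$ tends to a fixed positive multiple of $G(z)$. By Lebesgue differentiation, there is $c_*$ with $\mathbf E\mu=c_*\mathbf E\mu'$ in every configuration.

Now repeat the proof of Proposition 5.1 with $\Delta(Y)=\int_Yf\,d(\mu-c_*\mu')$. Both expressions in (5.1) vanish identically. So $\mathbf E[\Delta(X)^2]=O(r^{d/2})$ for every small $r$, and $\Delta(X)=0$. ∎

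**Proposition 5.8.** *Almost surely, $\mu_\epsilon\to\mu$ vaguely in $D$. Consequently $X$ is $d$-exact in $D$, with constant $c_*$.*

*Proof.* For compact $Y$, put $\mu^Y_\epsilon=\epsilon^{-A}\mathbf 1_{Y^\epsilon}\,dz$ and $\mu^Y=c_*\mathcal H^\phi|_Y$. Choose $Q_0=[-s,s)^2$, with $s\in(\frac14,\frac12)$, so that almost surely every member of $\mathcal Y(\mathbf D)$ that meets $\overline{Q_0}$ also meets its interior. This excludes only countably many $s$. Fix $\delta\in(0,\frac12)$, and for $\epsilon\le\frac14$ let
$$e_\epsilon=\max_{Y\in\mathcal Y(\mathbf D)}\Big(\big|\mu^Y_\epsilon(Q_0)-\mu^Y(Q_0)\big|-\delta\,\mu^Y(Q_0)\Big)^+ .$$

In any configuration with $\overline{2\mathbf D}\subset D$, we have $\mu(\partial Q_0)=0$. Also, either $X$ misses $\overline{Q_0}$ or $\mu(Q_0)>0$. Propositions 5.1 and 5.7 and Lemma 4.1(c) therefore give
$$\mathbf P_\infty[e_\epsilon>0]\to0.\tag{5.3}$$
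We have $\mu^Y_\epsilon(Q_0)\lesssim Z_\epsilon$, and $\mu^Y(Q_0)\lesssim Z_\epsilon$ on $\{e_\epsilon=0\}$. By (5.3) and Proposition 4.2, the family $(e_\epsilon)$ is bounded in every $L^p(\mathbf P_\infty)$.

Divide $Q_0$ into $a^{-2}$ equal squares, with $a$ small. For $\epsilon\le a/4$, Lemma 4.1(b) gives $e_\epsilon\le a^d\sum_je^{(j)}$, where the $e^{(j)}$ are local copies of $e=e_{\epsilon/a}$. Split them into boundedly many separated classes, as in Proposition 4.2.

The sum over a class is at most twice its largest term plus $a^{-2}$ times its third largest. For distinct $j,k,l$ in a class, Lemma 2.2(ii) and Hölder's inequality give
$$\mathbf E_\infty\big[(e^{(j)}e^{(k)}e^{(l)})^{p/3}\big]\lesssim\mathbf E_\infty[e^{2p/3}]^{3/2}\le\mathbf E_\infty[e^p]\,\mathbf P_\infty[e>0]^{1/2}.$$
It follows that
$$\|e_\epsilon\|_p\le C\Big(a^{d-2/p}+a^{d-2-6/p}\,\mathbf P_\infty[e_{\epsilon/a}>0]^{1/(2p)}\Big)\|e_{\epsilon/a}\|_p .$$
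Fix $p>2/d$ and then a small $a$. By (5.3), the factor on the right is at most $\frac12$ for small $\epsilon$. Hence $\|e_\epsilon\|_p\le C_\delta\,\epsilon^c$.

By Borel–Cantelli, $e_\epsilon\to0$ along $\epsilon=(1+\delta)^{-k}$. The area of $Y^\epsilon\cap Q_0$ is monotone in $\epsilon$. Letting $\delta\to0$, we conclude that almost surely $\mu_\epsilon^Y(Q_0)\to\mu^Y(Q_0)$ for all $Y\in\mathcal Y(\mathbf D)$.

By Lemma 4.1(a), absolute continuity and scaling, almost surely $\mu_\epsilon(Q)\to\mu(Q)$ for every dyadic square $Q$ that is small compared with its distance to $\partial D$. This implies vague convergence. ∎

## 6. Proofs of Theorems 1.1–1.3

*Proof of Theorem 1.3.* Adding a constant to $h$, we may assume $\theta_2=0$. Fix rational balls $B,B'$ with $\overline B\subset B'$ and $\overline{B'}\subset\mathbf H$. Condition on the two curves up to $T=T(B)$, on the event that $B$ is hit.

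Along the stopped curves, the conditional field in $D_T$ has the boundary data of a configuration whose starting points are the two tips. The means of the two fields thus differ by a bounded harmonic function that vanishes on $\partial D_T\cap\mathbf H$. Multiply it by a smooth cutoff that is compactly supported in $\mathbf H$ and equals $1$ near $\overline{B'}$. By Caccioppoli's inequality, the product lies in $H_0^1(D_T)$. By the Cameron–Martin theorem, the continuations up to their exit times $T'$ from $B'$ have equivalent laws in the two settings.

In either setting the curves are simple. So near any point of $B$ that both curves visit before $T'$, the stopped and the full intersection sets agree. By Proposition 5.8, the intersection is almost surely $d$-exact in a neighborhood of each such point. By simplicity and continuity, every intersection point in $\mathbf H$ is such a point for some $B,B'$. Since $d$-exactness is local, the theorem follows. ∎

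*Proof of Theorem 1.2.* Let $\kappa=16/\kappa'$. The cut set is the intersection of the left and right boundaries of the curve. These are flow lines from the target point with angle gap $\pi$ [MW17, Figure 2.5]. Thus $\rho=-\kappa/2$ and $2-A=d_{\rm cut}$. Apply Theorem 1.3 and conformal invariance. ∎

*Proof of Theorem 1.1.* Let $\kappa=16/\kappa'$ and $\rho=\kappa-4$, so that $2-A=d_{\rm double}$. We begin with the second assertion.

Put $y=\eta(\tau)$. By [Zha10, Theorem 1.1], given $y$, the outer boundary $\gamma$ of $\eta([0,\tau])$ is an $\mathrm{SLE}_\kappa(\underline\rho)$ from $y$ that ends on $\mathbf R_-$. Its weights are $\frac{3\kappa}2-4$ at $y^+$, and $2-\frac\kappa2$, $\kappa-4$, $-\frac\kappa2$ at $y^-$, $1$, $0$.

Given $\eta([0,\tau])$, the rest of $\eta$ is an $\mathrm{SLE}_{\kappa'}$ in the domain to the right of $\gamma$. By duality [MW17, Figure 2.5] and reversibility [MS16b], its left boundary $\gamma'$ is an $\mathrm{SLE}_\kappa(\kappa-4;\frac\kappa2-2)$ from $y$ to $\infty$ in that domain.

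Realize $\gamma$ as a flow line of a GFF. The three left weights sum to $-2$, so the boundary value on $\mathbf R_-$ is $\lambda$. Given $\gamma$, the field in the remaining domain, mapped to $\mathbf H$, has boundary values $\lambda$ on the left and $\lambda(\frac{3\kappa}2-3)$ on the right. Subtracting $(\rho+2)\lambda$ gives
$$-\lambda\big(1+(\kappa-4)\big)\qquad\text{and}\qquad\lambda\big(1+(\tfrac\kappa2-2)\big).$$
These are the boundary values for $\gamma'$. So $(\gamma,\gamma')$ has the law of a pair of flow lines from $y$ as in Theorem 1.3, with $\rho=\kappa-4$.

The set in the second assertion is $\gamma\cap\gamma'\cap\mathbf H$, and it is therefore $d$-exact. It is nonempty because $\kappa-4<\frac\kappa2-2$.

For $\sigma$-finiteness we use the decomposition in [MW17, Section 5, Lemma 5.2 and the proof of Lemma 5.1]. It covers $\mathcal D$ by countably many sets $P_\cap(z_j)$, each the intersection of two paths across a subdomain. The two paths share no boundary point of that subdomain other than their endpoints, because each avoids the side on which its weight is $\frac\kappa2-2$. Apart from these endpoints, each set is a conformal image of a relatively open part of the intersection of two flow lines with $\rho=\kappa-4$. By Theorem 1.3, each has $\sigma$-finite $\mathcal H^\phi$-measure.

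Finally, let $O$ be an open set that meets $\eta$, and choose a rational $t$ with $\eta(t)\in O$. By the conformal Markov property and scaling, the second assertion applies to the curve after time $t$, with $[1/m,\infty)$ in place of $[1,\infty)$. This holds simultaneously for all rational $t$ and all $m\in\mathbf N$. The corresponding hitting times decrease to $t$. So for large $m$ we obtain a set of double points of positive measure inside $O$. ∎
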